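# Hamilton cycles in sparse random graphs of minimum degree three, and in newborn cores

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k\ge3$. We prove that a uniformly random graph with $n$ vertices, $m$ edges and minimum degree at least $k$ contains, with high probability, $\lfloor (k-1)/2\rfloor$ edge-disjoint Hamilton cycles and, for even $k$, a further matching of size $\lfloor n/2\rfloor$. This holds for every $m\ge kn/2$, as conjectured by Cooper and Frieze. We prove the same for the $k$-core of the random graph process at the moment it appears. In particular, the 3-core is born Hamiltonian. Both results follow from an explicit criterion for random graphs with a given degree distribution.

## 1. Introduction

A graph on $n$ vertices has property $\mathcal A_k$ if it contains $\lfloor (k-1)/2\rfloor$ edge-disjoint Hamilton cycles and, when $k$ is even, a further edge-disjoint matching of size $\lfloor n/2\rfloor$. Thus $\mathcal A_3$ is Hamiltonicity. Let $G^{(k)}_{n,m}$ be uniform among graphs on $[n]$ with $m$ edges and minimum degree at least $k$. Throughout, $k\ge 3$ is fixed, and "whp" means with probability tending to 1.

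### Previous results

Bollobás, Cooper, Fenner and Frieze [4] proved that $G^{(k)}_{n,m}$ has $\mathcal A_k$ whp whenever $2m\ge C_kn$, for a large constant $C_k$. Cooper and Frieze [6], who prove a directed analogue, conjecture that the trivial condition $m\ge kn/2$ suffices; see also [8, Problem 4].

- For $k=3$ the best bound was $m>2.663n$, due to Anastos and Frieze [2]. Random cubic graphs are Hamiltonian by Robinson and Wormald [15].
- For $k\ge4$ and $m=cn$ with $c>k/2$, Anastos [1] proved a weakening of $\mathcal A_k$. For odd $k$ the last Hamilton cycle is replaced by a 2-factor. For even $k$ the matching may miss $o(n)$ vertices.

Bollobás, Cooper, Fenner and Frieze also conjectured that the $k$-core of the random graph process has $\mathcal A_k$ as soon as it is nonempty (see [13] and [8, Problem 5]). Krivelevich, Lubetzky and Sudakov [13] proved that it is Hamiltonian from that moment on for $k\ge15$, and Anastos [1] did so for $k\ge4$. The 3-core remained open.

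For general degree sequences of minimum degree at least four, Johansson [11] reduced Hamiltonicity to a Tutte-type condition on the graph.

### New results

**Theorem 1.** For every $m=m(n)$ with $kn/2\le m\le\binom n2$, whp $G^{(k)}_{n,m}$ has $\mathcal A_k$.

Let $K_t$ be the $k$-core of the random graph process after $t$ edges, and let $\tau=\min\{t:K_t\neq\emptyset\}$.

**Theorem 2.** Whp $K_\tau$ has $\mathcal A_k$. Also, for every sequence $t=t(n)$, whp $K_t$ is empty or has $\mathcal A_k$.

For the general criterion, consider degree sequences $(d_v)_{v\in[n]}$ with even sum such that, for some fixed $\alpha\in(0,1]$,

$$d_v\ge k,\qquad \sum_v e^{\alpha d_v}=O(n),\qquad \text{the empirical degree distribution converges to that of } D. \tag{1}$$

Let $\phi(x)=\mathbb E x^D$ and $\mathbb P(\hat D=j-1)=j\,\mathbb P(D=j)/\mathbb ED$. For $u\in[0,1]$ put

$$f(u)=\mathbb P\big(\mathrm{Bin}(\hat D,u)\le k-2\big),\qquad I(u)=\int_0^uf,\qquad h(u)=I(u)+I(f(u))-uf(u)-I(1).$$

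**Theorem 3.** Let $G$ be a uniformly random simple graph with degrees satisfying (1).

(a) If $h>0$ on $(0,1)$, then whp $G$ has $\mathcal A_k$.

(b) If $h(u)<0$ for some $u$, then whp $G$ does not have $\mathcal A_k$.

(c) If the $k$th derivative $\phi^{(k)}$ is log-concave on $(0,1)$, then $h>0$ on $(0,1)$.

For example, every mixture of degrees 3 and 4 gives a Hamiltonian graph whp. We do not treat the boundary case in which $h\ge0$ has an interior zero. We also do not claim that Theorem 2 holds for all $t\ge\tau$ simultaneously.

### Method

We use no Pósa rotations. We cut a sparse random set of edges and choose the *first* suitable 2-factor, in a fixed order, without seeing how the cut half-edges are paired. Cutting one more edge of this factor does not change the choice. It follows that every cycle of the factor passes through a cut edge. A second moment argument then shows that the hidden pairing closes one of many such factors into a Hamilton cycle. This reduces the problem to finding factors with prescribed edges, which we do with Tutte's theorem.

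The use of a canonical choice is related to the colouring argument of Fenner and Frieze [7]. Second moments over reconnections of paths appear in [6], and Lemma 7 is in the spirit of Kim and Wormald [12]. A log-concavity condition was used for matchings by Bohman and Frieze [3].

## 2. Preliminaries

In Sections 2–6, $G$ is the configuration model with degrees satisfying (1), that is, a uniform pairing of the $2m=\sum d_v$ half-edges. Since $\sum d_v^2=O(n)$, it is simple with probability bounded away from zero [9]. Write $d(U)=\sum_{v\in U}d_v$, and use the same convention for other functions on vertices. By Cauchy–Schwarz,

$$d(U)=O\big(\sqrt{n|U|}\big). \tag{2}$$

Set

$$q=\frac1{\log\log n},\quad \ell=\lceil(\log\log n)^2\rceil,\quad N=\lceil\log\log\log n\rceil,\quad \rho=1002,\quad \delta=\frac1{100(\rho+1)^2}.$$

A cycle is *short* if its length is at most $\ell$. *Mark* each edge independently with probability $q$. A vertex is *bad* if it has degree more than $N$ or meets a marked edge.

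**Lemma 4.** There is a constant $\gamma\in(0,1/4)$ such that whp the following hold.

- **(S1)** Every set $U$ of at most $\gamma n$ vertices spans at most $(1+\delta)|U|$ edges.
- **(S2)** No set of at most $10\ell$ vertices spans more edges than vertices. At most $\sqrt n$ vertices lie on cycles of length at most $2\ell$.
- **(S3)** If $U$ is connected, $|U|\le\gamma n$, and $U$ spans a cycle or $|U|\ge\log n$, then $U$ has at most $\delta|U|$ bad vertices.

*Proof.* Put $z=e^{\alpha N/4}$, so $z\to\infty$ and $qz^2\to0$. Let $\mathrm{bad}(U)$ count the bad vertices of $U$. Then

$$\mathbb E[z^{\mathrm{bad}(U)}\mid G]\le e^{\alpha d(U)/4}(1+qz^2)^{d(U)}\le e^{\alpha d(U)/2}.$$

Let $|U|=u\le n/4$ and $1\le j\le2u$. Any $j$ given pairs are present with probability at most $m^{-j}$. Using $x^{2j}\le(2j)!\,e^x$,

$$\mathbb P(e(U)\ge j)\le\frac{d(U)^{2j}}{2^jj!\,m^j}\le e^{\alpha d(U)/2}\Big(\frac{4j}{\alpha^2m}\Big)^j.$$

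Also $\sum_{|U|=u}e^{\alpha d(U)}\le O(n)^u/u!$. So, for a constant $A$,

$$\mathbb E\sum_{|U|=u}z^{\mathrm{bad}(U)}\mathbf 1\{e(U)\ge j\}\le A^u(u/n)^{j-u}.$$

Now sum over $u$ and apply Markov's inequality. For (S1) take $j=\lfloor(1+\delta)u\rfloor+1$ and $A\gamma^\delta\le1/2$. For (S2) take $j=u+1$ and $j=u$, and note that $A^{10\ell}=n^{o(1)}$. For (S3) take $j=u$ and $j=u-1$; the failure probability is at most

$$\sum_{u\ge1}(Az^{-\delta})^u+n\sum_{u\ge\log n}(Az^{-\delta})^u=o(1).\qquad∎$$

Call $G$ *sparse* if it is simple and satisfies (S1) and (S2). In a sparse graph, any family of vertex-disjoint cycles has $o(n)$ members. Moreover, if a subgraph $J$ has at most $\gamma n$ vertices and a vertex cover of size $y$, then

$$e(J)\le|V(J)|+y/4. \tag{3}$$

To see this, delete the vertices outside the cover that have degree at most one. This does not decrease $e(J)-|V(J)|$. If $t$ vertices outside the cover remain, then $2t\le(1+\delta)(y+t)$, so $t\le2y$. Now (S1) gives (3).

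Call an edge *clear* if both its ends are at distance more than $\rho$ from every bad vertex.

**Lemma 5.** Suppose $G$ is sparse, (S3) holds and $n$ is large. Then every cycle has a clear edge. Every cycle that is not short has at least $\ell/4$ clear edges lying on no short cycle.

*Proof.* Let $P$ be the cycle itself if its length is at most $\lceil\log n\rceil$. Otherwise let $P$ be a subpath with $\lceil\log n\rceil$ vertices. Suppose $x$ vertices of $P$ are within distance $\rho$ of a bad vertex.

In a breadth-first forest rooted at the bad vertices, let $\Phi$ be the union of the paths from these $x$ vertices to their roots. Let $U=V(\Phi\cup P)$, so $|U|\le(\rho+1)|P|$. By (S3), $\Phi$ has at most $\delta|U|$ components. The graph $\Phi\cap P$ has $x$ vertices, and its components are paths with at most $2\rho+1$ vertices. Hence

$$(1+\delta)|U|\ge e(\Phi\cup P)\ge|U|-\delta|U|+\frac{x}{2\rho+1}-\mathbf 1\{P\text{ is a path}\}.$$

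This gives $x\le|P|/10$, and the first claim follows.

By (S2), short cycles are more than $8\ell$ apart, and a cycle with length in $(\ell,9\ell]$ meets none of them. So if our cycle is not short, at most $|P|/4$ vertices of $P$ lie on short cycles. At least $0.3|P|-1\ge\ell/4$ edges of $P$ are therefore as required. ∎

## 3. From factors to Hamilton cycles

Let $r=\lfloor(k-1)/2\rfloor$. A *packing* consists of edge-disjoint 2-factors, with colours $1,\dots,r$, and, for even $k$, a further disjoint matching of size $\lfloor n/2\rfloor$.

A *prescription* is a family of at most $n\sqrt q$ *pieces* at pairwise distance at least 1000. Each piece is either a single *forbidden* edge or a three-edge path with a colour in $[r]$. We require every cycle of length at most 1000 to contain a forbidden edge.

Call $G$ *flexible* if, for every prescription, some packing avoids all forbidden edges and contains each prescribed path in the 2-factor of its colour.

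**Proposition 6.** The probability that $G$ is sparse and flexible but lacks $\mathcal A_k$ is $o(1)$.

We first need a fact about matchings. Let $\pi$ be a uniform perfect matching on $2t$ points. Say that $\pi$ *closes* a perfect matching $A$ if $A\cup\pi$ is a single cycle. This has probability

$$p_t=\prod_{j=2}^t\frac{2j-2}{2j-1}=\Theta(t^{-1/2}).$$

**Lemma 7.** If perfect matchings $A,B$ on $2t$ points have $c<t$ common pairs, then $\pi$ closes both with probability $O(p_tp_{t-c})$.

*Proof.* Let $a_tp_t^2$ be the largest such probability when $c=0$. Expose the partner $y$ of a point $x$. If $y\in\{A(x),B(x)\}$ and $t>1$, we fail. Otherwise delete $x,y$, add the pair $A(x)A(y)$ to $A$, and add $B(x)B(y)$ to $B$. This gives the same problem on $2t-2$ points.

If $x$ lies in a common pair, this step succeeds with probability $(2t-2)/(2t-1)$ and lowers $c$ by exactly one. So the probability in the lemma is at most $a_{t-c}\,p_tp_{t-c}$, and it remains to bound $a_t$.

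If $c=0$, a step creates at most two common pairs. It creates none unless $y$ is one of $A(B(A(x)))$, $B(A(B(x)))$, $B(A(x))$. So for $t\ge5$, with $a^*=\max_{2\le j<t}a_j$,

$$a_tp_t^2\le\frac{a^*p_{t-1}}{2t-1}\big[(2t-3)p_{t-1}+3(p_{t-3}-p_{t-1})\big]\le a^*p_t^2\big(1+O(t^{-2})\big).$$

Hence $a_t$ is bounded. ∎

*Proof of Proposition 6.*

**Step 1: cutting.** Give each marked edge an independent uniform label $(j,i)\in[N]\times[r]$. We call $j$ its *trial*. A marked half-edge is *isolated* if no other marked half-edge is within distance $\rho$ of it in the graph of unmarked edges. Let $R$ be the set of marked edges with both halves isolated. Let $T_{j,i}$ be the set of halves of edges in $R$ with label $(j,i)$, and write $|T_{j,i}|=2t_{j,i}$. We call these half-edges *terminals*.

Let $\mathcal I$ record $G-R$, its marks and labels, and the sets $T_{j,i}$. Isolation does not depend on how the marked half-edges are paired. So, given $\mathcal I$, the pairings $\pi_{j,i}$ of the sets $T_{j,i}$ are independent and uniform.

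Independently of everything else, give each half-edge $x$ a *successor* $\xi(x)$, chosen uniformly among the other half-edges at its vertex.

Fix a trial $j$. Consider colourings of all half-edges by $0,1,\dots,r$ and, for even $k$, an extra colour $*$. Such a colouring is *admissible* if:

- the two halves of each edge of $G-R$ have the same colour;
- each colour in $[r]$ appears exactly twice at each vertex;
- for even $k$, colour $*$ appears at most once at each vertex and $2\lfloor n/2\rfloor$ times in all;
- the terminals in $T_{j,i}$ and their successors have colour $i$, and the terminals of other trials have colour 0;
- no short cycle of $G-R$ is monochromatic in a colour from $[r]$.

Fix in advance a total order on all colourings. Let $\chi_j$ be the first admissible colouring, if there is one. It depends only on $(\mathcal I,\xi)$. Its edges of colour $i\in[r]$ in $G-R$ form paths and cycles. The paths define a perfect matching $A_i(\xi)$ on $T_{j,i}$. Call $\chi_j$ *acyclic* if there are no such cycles for any $i\in[r]$.

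**Step 2: $\chi_j$ exists.** Suppose $G$ is sparse and flexible and (S3) holds. Extend each edge of $R$ with label $(j,i)$ by its two successor edges, to get a path of colour $i$. Forbid the other edges of $R$, and forbid one clear edge on each short cycle. Distinct edges of $R$ are more than $\rho$ apart in $G$. So this is a prescription provided $|R|\le2qm$, which holds whp. A packing that obeys it gives an admissible colouring.

**Step 3: $\chi_j$ is acyclic.** An *outcome* consists of $G$, the marks and labels, and the successors of the marked half-edges. Let $\mathcal B$ be the set of outcomes in which $G$ is sparse, (S3) holds, and $\chi_j$ exists but is not acyclic.

For $\omega\in\mathcal B$, choose a cycle of $G-R$ with some colour $i\in[r]$. It is not short. Let $e$ be any of the at least $\ell/4$ edges on it given by Lemma 5. Form $\omega'$ by marking $e$ with label $(j,i)$ and choosing its two successors along the cycle. The ends of $e$ have degree at most $N$, so

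$$\mathbb P(\omega')\ge\frac{q}{rN^3}\,\mathbb P(\omega).$$

Since $e$ is clear and on no short cycle, $R$ becomes $R\cup\{e\}$, and the short cycles of $G-R$ do not change. Thus every colouring admissible for $\omega'$ is admissible for $\omega$, and $\chi_j(\omega)$ remains admissible. Therefore

$$\chi_j(\omega')=\chi_j(\omega).$$

In $\omega'$, the edge $e$ is a common pair of $\pi_{j,i}$ and $A_i(\xi)$. Given $(\mathcal I,\xi)$, the expected number of such pairs is at most $t_{j,i}/(2t_{j,i}-1)\le1$ for each $i$. The map $(\omega,e)\mapsto(\omega',e)$ is injective. Hence

$$\mathbb P(\mathcal B)\cdot\frac\ell4\cdot\frac q{rN^3}\le r,$$

and so $\mathbb P(\mathcal B)=o(1)$.

**Step 4: most trials are good.** Call trial $j$ *good* if the following conditions on $\mathcal I$ hold.

1. $t_{j,i}\ge qm/(2rN)$ for all $i$.
2. At most $\sqrt n$ vertices lie on cycles of $G-R$ of length at most $2\ell$.
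3. With probability at least $1/2$ over $\xi$, the colouring $\chi_j$ exists and is acyclic.

A marked edge misses $R$ only if it lies on a short cycle or within distance $\rho$ of another marked edge. This event is independent of the edge's own mark and label. For sparse $G$, repeated use of (2) shows that it holds for $o(n)$ edges in expectation. So condition 1 holds whp, by the Chernoff and Markov inequalities. Condition 2 follows from (S2). Steps 2 and 3 handle condition 3, since $\xi$ is independent of $G$ and the marks.

Thus the probability that $G$ is sparse and flexible and trial $j$ is not good is $o(1)$, uniformly in $j$. By Markov's inequality, the probability that $G$ is sparse and flexible with fewer than $N/2$ good trials is $o(1)$.

**Step 5: closing.** Condition on $\mathcal I$, and let $j$ be good. Define a function of the pairings $(\pi_{j,i})_{i\le r}$ by

$$Z_j=\mathbb P_\xi\big(\chi_j\text{ exists and is acyclic, and }\pi_{j,i}\text{ closes }A_i(\xi)\text{ for all }i\big).$$

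If $Z_j>0$, then $G$ has $\mathcal A_k$. Also $\mathbb EZ_j\ge\frac12\prod_ip_{t_{j,i}}$.

Take independent copies $\xi,\xi'$. All degrees are at least three, so they differ at each terminal with probability at least $1/2$. Except with probability $e^{-\sqrt n}$, they differ on at least a third of each $T_{j,i}$.

Suppose $\xi(x)\ne\xi'(x)$, but $x$ has the same partner in $A_i(\xi)$ and $A_i(\xi')$. The two corresponding paths have the same ends and different first edges. So either one of them is longer than $\ell$, or the vertex of $x$ lies on a cycle of length at most $2\ell$. There are only $O(n/\ell+\sqrt n)=o(t_{j,i})$ such terminals. Hence at least $t_{j,i}/4$ pairs of $A_i(\xi)$ are not in $A_i(\xi')$. By Lemma 7,

$$\mathbb EZ_j^2\le O\Big(\prod_ip_{t_{j,i}}^2\Big)+e^{-\sqrt n}=O\big((\mathbb EZ_j)^2\big).$$

So $\mathbb P(Z_j>0\mid\mathcal I)$ is bounded away from zero. Given $\mathcal I$, these events are independent for different trials. Since $N\to\infty$, the proposition follows. ∎

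## 4. A deterministic factor lemma

A packing has $s=\lceil(k-1)/2\rceil$ classes. We build them one at a time, starting with the matching if there is one. Let $b_i\in\{1,2\}$ be the degree of class $i$, and let $k_i=b_i+\dots+b_s$. Then $k_1=k-1$, $k_s=2$, and $k_i\ge b_i+2$ for $i<s$.

Fix a prescription. Suppose classes $1,\dots,i-1$ have been chosen *consistently*: they are edge-disjoint, and each contains exactly those prescribed edges that have its colour. An edge is *available* if it is unused and lies in no piece. Each vertex outside the pieces has at least $k_i+1\ge3$ available edges.

A *host* is a spanning subgraph $H$ of available edges that contains, at each vertex, either at least three edges or all the available ones.

Put $\gamma_1=\gamma/100$. A pair $(S,T)$ of disjoint vertex sets is *large* if $|S|+|T|\ge\gamma_1n$. Call $H$ *$(b,\eta)$-robust* if:

- **(R1)** $\Psi(S,T):=b|S|-b|T|+\sum_{v\in T}d_{H-S}(v)>\eta n$ for every large pair;
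- **(R2)** every cut with at least $\gamma_1n$ vertices on each side has more than $\eta n$ edges.

Adding edges preserves robustness. Deleting an edge lowers each quantity by at most 2.

**Lemma 8.** Fix $\eta>0$, and let $G$ be sparse with $n$ large. If a host $H$ is $(b_i,\eta)$-robust, then class $i$ can be chosen consistently, with all its unprescribed edges in $H$.

*Proof.* Write $b=b_i$. Let $a(v)$ be $b$ minus the number of edges at $v$ prescribed for this class. If $b=1$ and $n$ is odd, reset $a(v_0)=0$ at one vertex $v_0$. Then $a([n])$ is even. We need a subgraph of $H$ with degrees $a$. Put $\bar a=d_H-a$.

Call $v_0$ and the vertices of the pieces *exceptional*. There are $o(n)$ of them, and all other vertices have $a=b$ and $d_H\ge3$. A vertex on a path of a later colour has at least $k_i-1\ge b+1$ available edges. It follows that $a,\bar a\ge0$ everywhere. Call a vertex *rigid* if $a=0$ or $\bar a=0$ there. For $b=1$, only $v_0$ can be rigid. For $b=2$, a rigid vertex is an end of a forbidden edge or an inner vertex of a path of the current colour.

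For disjoint $S,T$, call a component $C$ of $H-S-T$ *odd* if $a(C)+e(C,T)$ is odd. By Tutte's theorem [17], the required subgraph exists unless some pair has

$$\operatorname{def}(S,T):=a(S)+\bar a(T)-e(S,T)-\#\{\text{odd components}\}<0.$$

Moreover, $\operatorname{def}(S,T)$ is even, because $a([n])$ is. Suppose such a pair exists, and choose one with $S\cup T$ maximal.

**The pair is not large.** Suppose $v\notin S\cup T$ has degree at most one in $H-S-T$. Moving $v$ into $S$, or into $T$, changes $a(S)+\bar a(T)-e(S,T)$ by two integers whose sum is at most 1. So one of the moves does not increase it. That move destroys at most one odd component, so def stays negative. This contradicts maximality.

Hence every component contains a cycle, and there are $o(n)$ components. Thus $\operatorname{def}(S,T)\ge\Psi(S,T)-o(n)$, and (R1) gives $|S|+|T|<\gamma_1n$.

**Localising.** Call a component *small* if it has at most $\gamma n/4$ vertices, and let $U$ be the union of the small components. Then $|U|<\gamma n/4$. Otherwise some union $U'$ of small components has size in $[\gamma n/4,\gamma n/2]$, and $U'\cup S\cup T$ spans at least $\frac32|U'|-o(n)$ edges, contrary to (S1).

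Let $J$ be the graph on $S\cup T\cup U$ formed by the edges of $H$ that join $S$ to $T$ or meet $U$. For a component $Y$ of $J$, write $S_Y,T_Y,U_Y$ for its three parts, and put

$$\psi(Y)=a(S_Y)+\bar a(T_Y)-e(S_Y,T_Y)-\#\{\text{odd components in }U_Y\}.$$

We claim that $\psi(Y)\ge0$.

Let $Y$ have $x$ exceptional vertices. As a vertex cover of $Y$, take $S_Y\cup U_Y$ if $b=2$, and $T_Y\cup U_Y$ if $b=1$. Let $y$ be its size. By simplicity and (S1), each small component $C$ has $e(C)+1\le\frac32|C|$. So $C$ meets at least $\frac32|C|+1$ edges, less 3 for each of its exceptional vertices. Together with (3), this gives

$$\psi(Y)\ge b|S_Y|+(3-b)|T_Y|+\tfrac32|U_Y|-3x-e_J(Y)\ge\frac y4-3x. \tag{4}$$

If $Y$ meets at least two pieces, then each of them starts a path in $Y$ with 500 vertices. These paths are disjoint, and each has at least 250 cover vertices. So in all cases $x\le5+y/60$. Now (4) proves the claim when $y\ge75$.

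If $y<75$, then $H[Y]$ has diameter less than 150. So it meets at most one piece. It is also a tree, since $H$ has girth more than 1000. We find $F\subseteq H$ with degree $a(v)$ at every $v\in Y$, with no condition outside $Y$.

- If $Y$ has at most one rigid vertex, root the tree there (or anywhere, if there is none) and choose edges greedily outwards. Each later vertex has one decided edge and $a,\bar a\ge1$, so it can be completed.
- Otherwise $Y$ has exactly two rigid vertices, and they are joined by a prescribed edge. This edge closes a cycle of length at most 150 with the tree, so it is forbidden. Hence $a=2$ throughout $Y$. Put the tree path between the two vertices into $F$, together with the remaining edge at each of them, and continue greedily outwards.

Now $a(S_Y)$ counts the edges of $F$ at $S_Y$, and $\bar a(T_Y)$ counts the edges of $H-F$ at $T_Y$. Each $S_Y$–$T_Y$ edge is counted once. By parity, each odd component in $U_Y$ sends an edge of $F$ to $S_Y$ or an edge of $H-F$ to $T_Y$. So $\psi(Y)\ge0$, as claimed.

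**Conclusion.** Since $\operatorname{def}(S,T)\le-2$, at least two components of $H-S-T$ are not small. There are at most $4/\gamma$ such components, so $\sum_Y\psi(Y)=O(1)$. By (4), the covers have total size $o(n)$. Hence $|U|=o(n)$, and $e(S,T)=o(n)$ by (2). Therefore $a(S)+\bar a(T)=o(n)$, which gives $|S\cup T|=o(n)$. By (2), a component that is not small sends only $o(n)$ edges to the rest of $H$. This contradicts (R2). ∎

## 5. Almost-factors survive thinning

We use the following theorem of Salez [16, Theorem 1]. Suppose graphs with $n$ vertices and $O(n)$ edges converge locally to the unimodular Galton–Watson tree with degree distribution $D$. No minimum degree is assumed. Then the largest number of edges in a subgraph of maximum degree at most $k-1$, divided by $n$, tends to

$$\frac{\mathbb ED}2\min_{u\in[0,1]}\big[I(u)+I(f(u))-uf(u)\big]. \tag{5}$$

The form printed in [16] is obtained from this by the identity

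$$\mathbb ED\cdot I(u)=\mathbb E\min\{k-1,\mathrm{Bin}(D,u)\}=(k-1)\,\mathbb P(\mathrm{Bin}(D,u)\ge k)+\mathbb ED\cdot uf(u).$$

The configuration model converges locally in probability to this tree. Under (1) we have $\mathbb ED\cdot I(1)=k-1$, so (5) equals $\frac{k-1}2+\frac{\mathbb ED}2\min h$. This proves Theorem 3(b).

Under (1), $f(0)=1$, $f(1)=0$ and $h(0)=h(1)=0$. With $g=f\circ f$, differentiation gives

$$f'(u)=-\frac{u^{k-2}\phi^{(k)}(1-u)}{(k-2)!\,\mathbb ED},\qquad h'(u)=|f'(u)|\,\big(u-g(u)\big). \tag{6}$$

Let $\Lambda=\max|f'|$. Since $f'(0)=0$, we have $g'(0)=g'(1)=0$. So $u-g(u)\ge u/2\ge(1-f(u))/(2\Lambda)$ near 0, and similarly $g(u)-u\ge f(u)/(2\Lambda)$ near 1. Integrating,

$$h\ge\frac{(1-f)^2}{4\Lambda}\ \text{ near }0,\qquad h\ge\frac{f^2}{4\Lambda}\ \text{ near }1. \tag{7}$$

**Lemma 9.** Suppose $h>0$ on $(0,1)$. Delete each edge of $G$ independently with a fixed probability $\varepsilon\in(0,1)$. Whp the remainder has a subgraph of maximum degree at most $k-1$ with $(k-1)n/2-O(\varepsilon^2n)$ edges. The implied constant does not depend on $\varepsilon$.

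*Proof.* Put $p=1-\varepsilon$. The local limit now has degree distribution $\mathrm{Bin}(D,p)$, which replaces $f(t)$ by $f(pt)$. After the substitution $u=pt$, formula (5) becomes

$$\frac{k-1}2+\frac{\mathbb ED}2\min_{0\le u\le p}\Big[h(u)-\int_{pf(u)}^{f(u)}f\Big].$$

Put $y=f(u)(1-f(u))$. By (7) and compactness, $h(u)\ge cy^2$ on $[0,1]$ for some $c>0$. The integral is at most $\varepsilon f(u)\cdot\Lambda(1-pf(u))\le\Lambda\varepsilon(y+\varepsilon)$. Finally, $cy^2-\Lambda\varepsilon(y+\varepsilon)\ge-O(\varepsilon^2)$. ∎

## 6. Flexibility

**Proposition 10.** If $h>0$ on $(0,1)$, then the probability that $G$ is sparse but not flexible is $o(1)$.

Together with Lemma 4 and Proposition 6, this proves Theorem 3(a).

### Set-up

Let $\varepsilon$ be a sufficiently small constant. Implied constants in this section do not depend on $\varepsilon$, and $\tilde O(\theta)$ means $O(\theta\log(1/\varepsilon))$. Choose powers of $\varepsilon$, with fixed distinct exponents, such that

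$$\varepsilon^2=\varepsilon_0<\zeta_1<\varepsilon_1<\dots<\varepsilon_{s-1}<\zeta_s=\varepsilon^{1.3}<\varepsilon_s=\varepsilon.$$

By (2), there is a constant $\gamma_2>0$ such that

$$\text{every large pair with }|S|\le d(T)+O(\varepsilon n)\text{ has }|T|\ge\gamma_2n. \tag{8}$$

We take $\gamma_2\le\gamma_1$.

Give the edges independent uniform weights in $[0,1]$. Let $W_i$ be the set of edges of weight at most $\varepsilon_i$, and let $W=W_s$. Fix an order on all sets of pairs of half-edges, with larger sets first. Let $Q$ be the first subgraph of $G-W$ with maximum degree at most $k-1$.

Whp $|W_i|\le2\varepsilon_im$ for all $i$. By Lemma 9, whp all but $O(\varepsilon^2n)$ vertices have degree $k-1$ in $Q$. The deterministic estimates below assume these two facts and that $G$ is sparse.

We use two ways of exposing the randomness.

**(E1)** *Given $(G,Q)$, a set $A$ of at least $\gamma_2n$ vertices carries $\Omega(\varepsilon_in)$ half-edges of $W_i$, except with probability $e^{-\Omega(\varepsilon_in)}$.*

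Lowering a weight outside $Q$ does not change $Q$. So those weights are conditioned on a decreasing event. By Harris's inequality, $W_i$ dominates an independent $\varepsilon_i$-sample of $G-Q$. Every vertex meets an edge of $G-Q$, so Chernoff's bound applies.

**(E2)** *Condition on $G-W_i$ and its weights; these determine $Q$. Suppose $A$ and $B$, possibly equal, each carry at least $\theta n$ half-edges of $W_i$. Then $\Omega(\theta^2n/\varepsilon_i)$ edges of $W_i$ join $A$ to $B$, except with probability $e^{-\Omega(\theta^2n/\varepsilon_i)}$.*

Here $W_i$ is a uniform pairing of at most $4\varepsilon_im$ points. Choose disjoint sets of $\lfloor\theta n/2\rfloor$ points at $A$ and at $B$. Expose the partners of $\lfloor\theta n/5\rfloor$ points of the first set, one at a time. Each lies in the second set with conditional probability $\Omega(\theta/\varepsilon_i)$, and Chernoff's bound applies again.

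We next list the possible remainders of $Q$ after each stage. Put $\mathcal L_1=\{Q\}$. To form $\mathcal L_{i+1}$, consider every choice of

- a graph $L\in\mathcal L_i$,
- a set $Z\subseteq L$ of at most $\varepsilon_in$ edges, and
- a function $[n]\to\{0,\dots,b_i\}$ that differs from $b_i$ at no more than $7\varepsilon_im$ vertices.

If $L-Z$ has a subgraph with these degrees, let $F'$ be the first one, and put $L-F'$ into $\mathcal L_{i+1}$.

These families depend only on $Q$, and $|\mathcal L_i|\le e^{\tilde O(\varepsilon_{i-1})n}$. In each $L\in\mathcal L_i$, all but $O(\varepsilon_{i-1}n)$ vertices have degree $k_i$. Each component of $L$ contains a cycle or a vertex of degree at most one, so $L$ has $O(\varepsilon_{i-1}n)$ components.

Let $X_i=W_i$ for $i<s$, and let $X_s=G-Q$.

**Lemma 11.** Whp, if $G$ is sparse, then $L\cup X_i$ is $(b_i,\zeta_i)$-robust for all $i\le s$ and all $L\in\mathcal L_i$.

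*Proof.* In any graph, call two vertices equivalent if a walk of even length joins them. Each component has at most two equivalence classes. Let $\mathcal T_i$ consist of all unions of classes of $L-Z$, over all $L\in\mathcal L_i$ and all $Z\subseteq L$ with $|Z|\le2k\zeta_in$. This family depends only on $Q$ and has size $e^{\tilde O(\zeta_i)n}$. Union bounds with (E1) and then (E2) show that whp

$$\text{any }A,B\in\mathcal T_i\text{ of size at least }\gamma_2n\text{ are joined by }\Omega(\varepsilon_in)\text{ edges of }W_i. \tag{9}$$

If a cut has at most $\zeta_in$ edges of $L$, then both its sides are in $\mathcal T_i$. So (9) gives (R2).

For (R1), suppose a large pair has $\Psi(S,T)\le\zeta_in$. Put $\sigma=\mathbf 1_S-\mathbf 1_T$. For an edge $e=uv$, let $\sigma_e=\sigma(u)+\sigma(v)$, with positive and negative parts $\sigma_e^\pm$. The sum in the definition of $\Psi$ equals $\sum_e\sigma_e^-$. Since $L$ is almost $k_i$-regular,

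$$\Psi(S,T)=\sum_{e\in L}\Big[\frac{b_i}{k_i}\sigma_e^++\Big(1-\frac{b_i}{k_i}\Big)\sigma_e^-\Big]+\sum_{e\in X_i}\sigma_e^-+O(\varepsilon_{i-1}n). \tag{10}$$

**Case $i<s$.** Both coefficients in (10) are at least $1/k$. So all but $2k\zeta_in$ edges of $L$ have $\sigma_e=0$, and hence $T\in\mathcal T_i$. Also, all but $O(\zeta_in)$ vertices of $S$ have a neighbour in $T$, so $|T|\ge\gamma_2n$ by (8). By (9), $T$ spans $\Omega(\varepsilon_in)$ edges of $W_i$. Each contributes 2 to (10), a contradiction.

**Case $i=s$.** Now $b_s=k_s=2$. Let $X$ be $G-Q$ or $G-Q-W$, and let $\zeta\in[\zeta_s,\varepsilon]$. Call a large pair *$(X,\zeta)$-closed* if, for some set $Z$ of at most $\zeta n$ edges,

$$\text{all }(L-Z)\text{-neighbours of }S\text{ lie in }T,\quad\text{and all }(X-Z)\text{-neighbours of }T\text{ lie in }S. \tag{11}$$

By (8), a closed pair has $|T|\ge\gamma_2n$.

We claim that every closed pair contains a member of a family $\mathcal C(L,X,\zeta)$ of $e^{\tilde O(\zeta)n}$ closed pairs that depends only on $L,X,\zeta$.

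First, no disjoint pair $(S',T')$ satisfying (11) has total size in $[\gamma_1n,2\gamma_1n]$. Such a pair would have at least $2|S'|+|T'|-O(\varepsilon n)$ edges between its parts. Then (3) gives $|S'|=O(\varepsilon n)$, and so $|T'|\le d(S')+O(\varepsilon n)=O(\sqrt\varepsilon\,n)$, a contradiction.

Now fix a closed pair and its set $Z$. Each of its vertices generates a smallest subpair satisfying (11). Unions of these subpairs also satisfy (11). By the gap just proved, one of the generated subpairs must itself be large. It is determined by $Z$, the vertex, and the side containing that vertex. This proves the claim.

Apply (E1) to all members of the families $\mathcal C(L,G-Q,\varepsilon^{1.1})$, $L\in\mathcal L_s$. These are determined by $(G,Q)$. Whp, in every $(G-Q,\varepsilon^{1.1})$-closed pair, $T$ carries $\Omega(\varepsilon n)$ half-edges of $W$.

It follows that in every $(G-Q-W,2\zeta_s)$-closed pair, $T$ carries at least $\varepsilon^{1.1}n/2$ half-edges of $W$. Otherwise, adding the corresponding edges to $Z$ would give a $(G-Q,\varepsilon^{1.1})$-closed pair with too few.

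Next apply (E2) to the members of the families $\mathcal C(L,G-Q-W,2\zeta_s)$, which are determined by $G-W$. There are $e^{\tilde O(\varepsilon^{1.3})n}$ of them, and each fails with probability $e^{-\Omega(\varepsilon^{1.2}n)}$. So whp, in every $(G-Q-W,2\zeta_s)$-closed pair, $T$ spans $\Omega(\varepsilon^{1.2}n)$ edges of $W$.

By (10), our pair is $(G-Q-W,2\zeta_s)$-closed. These edges of $W$ therefore contribute $\Omega(\varepsilon^{1.2}n)$ to (10). This contradicts $\Psi\le\varepsilon^{1.3}n$. ∎

*Proof of Proposition 10.* Assume the conclusion of Lemma 11, and take any prescription. Before stage $i$ we maintain a graph $L_i\in\mathcal L_i$ such that all but $O(\varepsilon_{i-1}n)$ of the edges used so far lie in $Q-L_i$. Start with $L_1=Q$.

All but $O(\varepsilon_{i-1}n)$ edges of $L_i\cup X_i$ are available. Take the available ones. At each vertex of degree less than three, add up to three more available edges to obtain a host. This host is $(b_i,\zeta_i/2)$-robust, so Lemma 8 supplies class $i$. Let $F$ be its set of unprescribed edges.

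If $i<s$, then $k_i\ge3$, so only $O(\varepsilon_{i-1}n)$ edges were added. Hence $|F\setminus L_i|\le3\varepsilon_im$, and the degrees of $F\cap L_i$ differ from $b_i$ at no more than $7\varepsilon_im$ vertices. Let $Z$ be the set of unavailable edges of $L_i$. Replace $F\cap L_i$ by the first subgraph $F'$ of $L_i-Z$ with the same degrees. The class remains consistent, and $L_{i+1}=L_i-F'$ has the required properties.

After stage $s$ we have a packing that obeys the prescription. ∎

## 7. Proofs of Theorem 3(c) and Theorem 1

*Proof of Theorem 3(c).* By (6), $(\log|f'|)''<0$ on $(0,1)$. So the Schwarzian derivative

$$\mathcal Sf=(\log|f'|)''-\tfrac12\big((\log|f'|)'\big)^2$$

is negative. By its chain rule, $\mathcal Sg=(\mathcal Sf\circ f)(f')^2+\mathcal Sf<0$. Therefore

$$\big((g')^{-1/2}\big)''=-\tfrac12(g')^{-1/2}\,\mathcal Sg>0,$$

so $g'=1$ at no more than two points of $(0,1)$. By Rolle's theorem, $g$ has at most one fixed point besides 0 and 1. By (6), $h'$ has at most one zero in $(0,1)$. Since $h(0)=h(1)=0$, the function $h$ has no interior zero, and it is positive by (7). ∎

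*Proof of Theorem 1.* By passing to subsequences, assume $m/n\to c\in[k/2,\infty]$. The case $c=\infty$ is covered by [4], so let $c<\infty$.

Choose a uniform sequence in $[n]^{2m}$ in which every vertex appears at least $k$ times, and pair consecutive entries. Given its degrees, this multigraph is a configuration model. Given that it is simple, it is $G^{(k)}_{n,m}$. So it suffices to show that whp its degrees satisfy (1), with $\phi^{(k)}$ log-concave.

Let $v\le\lceil n/2\rceil$, and condition on $d_1,\dots,d_{v-1}$. Replacing one occurrence of $v$ by a later vertex shows that

$$(j+1)(n-v)\,\mathbb P(d_v=j+1)\le2m\,\mathbb P(d_v=j)\qquad(j\ge k).$$

So the conditional expectation of $e^{2d_v}$ is $O(1)$. Chebyshev's inequality for martingales gives $\sum_{v\le\lceil n/2\rceil}e^{d_v}=O(n)$ whp. The other half of the vertices is symmetric.

If $c=k/2$, then $D=k$ and $\phi^{(k)}$ is constant. If $c>k/2$, the degrees are independent Poisson variables truncated to $[k,\infty)$, with mean $2m/n$, conditioned to have sum $2m$ (see [4, 6]). By the local limit theorem, this condition has probability $\Theta(n^{-1/2})$. By Hoeffding's inequality, the empirical distribution converges to a truncated Poisson law, with parameter $\lambda$ say. Then $\phi^{(k)}(x)$ is proportional to $e^{\lambda x}$, which is log-concave. ∎

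## 8. Proof of Theorem 2

Let $\lambda$ minimise $x/\mathbb P(\mathrm{Po}(x)\ge k-1)$, with minimum value $c_k$. We use the following known facts from [14] and [5]; see also [10, Theorem 1.4, Remarks 1.6 and 1.8].

- Whp $\tau=c_kn/2+o(n)$, and $K_\tau$ has $(\mathbb P(\mathrm{Po}(\lambda)\ge k)+o(1))n$ vertices.
- For fixed $c>c_k$ and $d\ge k$, whp $K_{\lfloor cn/2\rfloor}$ has $(\mathbb P(\mathrm{Po}(\lambda_c)=d)+o(1))n$ vertices of degree $d$. Here $\lambda_c>\lambda$, and $\lambda_c\to\lambda$ as $c\downarrow c_k$.

Given its vertex set and number of edges, $K_t$ is uniform among graphs of minimum degree at least $k$. If it is nonempty, it contains $K_\tau$. So the second statement of Theorem 2 follows from Theorem 1.

The newborn core is not uniform in this sense. It is biased by its number of *critical* edges, those whose deletion leaves an empty $k$-core. We show that this bias is harmless.

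### The stripping process

For a graph with $\mu$ edges and $n_d$ vertices of degree $d$, put

$$\beta=\frac{k(k-1)n_k}{2\mu}-1.$$

Minimality of $\lambda$ gives $\mathbb P(\mathrm{Po}(\lambda)\ge k-1)=(k-1)\,\mathbb P(\mathrm{Po}(\lambda)=k-1)$. So the limiting value of $\beta$ is zero for the truncated Poisson law with parameter $\lambda$, and negative for larger parameters. Also $\lambda>k-2$ [10, (1.9)].

Choose $t_0$ with $2t_0/n\downarrow c_k$ sufficiently slowly. Then whp $K_{t_0}$ satisfies (1) with $\alpha=1$ and this truncated Poisson limit, and its value $\beta_0$ is negative and $o(1)$. By (2), whp $J:=e(K_{t_0})-e(K_\tau)=o(n)$. Choose a deterministic $j_1=o(n)$, with $j_1\ge n^{0.9}$, such that whp $J\le j_1$ and $|\beta_0|=o(j_1/n)$.

Run time backwards from $t_0$. Each new core arises from the previous one by deleting a uniform edge and taking the $k$-core. Condition on the degrees of $K_{t_0}$, and run this process on the configuration model. It suffices to show that

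$$\mathbb P\big(J\le j_1,\text{ and the last nonempty core is simple and lacks }\mathcal A_k\big)=o(1). \tag{12}$$

Call a half-edge *light* if its vertex has current degree less than $k$. At each step take a light half-edge, or a uniform half-edge if none is light. Expose its partner and delete the edge.

After $j$ steps, let $Y_j$ be the number of light half-edges, and let $\mu_j,\beta_j$ be the current values of $\mu,\beta$. Call $j$ a *zero* if $Y_j=0$. At a zero, the remaining graph is a core, and given the history it is a configuration model. The last zero at which edges remain is $J$.

While $Y_j>0$, its increment is $k-2$ if the partner is at a vertex of degree $k$, is $-2$ if the partner is light, and is $-1$ otherwise. At a zero, two uniform half-edges are deleted. So for $j\le j_1$,

$$\mathbb E[Y_{j+1}-Y_j\mid\text{history}]=\beta_j-\frac{Y_j}{2\mu_j}+(2+\beta_j)\mathbf 1\{Y_j=0\}+O(1/n). \tag{13}$$

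**Lemma 12.** For every $\eta>0$ there is a constant $A$ such that, with probability at least $1-\eta-o(1)$, either $J>j_1$, or $J$ is among the first $An^{1/3}$ zeros $j\le j_1$ with $|\beta_j|\le An^{-1/3}$.

*Proof.* All times below are at most $j_1$. Each step changes $\beta$ by $O(1/n)$, so $\beta_j=o(1)$. Put

$$w_j=\sqrt{\mu_0/\mu_j},\qquad B_j=\sum_{i<j,\ Y_i=0}w_{i+1}(2+\beta_i).$$

Each term of $B_j$ lies in $[1,3]$. By (13),

$$Z_j:=w_jY_j-B_j=\sum_{i<j}w_{i+1}\beta_i+M_j+O(1),$$

where $M$ is a martingale with bounded increments. If $j<j'$ are zeros, then

$$\#\{\text{zeros in }[j,j')\}\le B_{j'}-B_j=Z_j-Z_{j'}. \tag{14}$$

Whp $\max|M_j|\le n^{0.6}$. So every interval of length $L$ contains $o(L)+O(n^{0.6})$ zeros.

At a step that is not a zero, $n_k$ has mean increment $((k+1)n_{k+1}-kn_k)/(2\mu_j-1)$. Thus $\beta$ has mean increment

$$\frac{\lambda-k+2+o(1)}{2\mu_j}=\frac{\kappa+o(1)}n$$

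for a constant $\kappa>0$. Azuma's inequality and the bound on the number of zeros give, whp and uniformly in $j,j'$,

$$\beta_{j'}-\beta_j=(\kappa+o(1))(j'-j)/n+O(n^{-0.4}). \tag{15}$$

In particular, there is a first time $j^*\le j_1$ with $\beta_{j^*}\ge0$, and $\beta_{j^*}=O(1/n)$.

For $i\ge0$, let $\nu_i$ be the first time that $\beta_j\ge-2^in^{-1/3}$. By Doob's inequality, $M$ moves by more than $A'2^in^{1/3}$ during the $2^{i+2}n^{2/3}/\kappa$ steps after $\nu_i$ with probability $O(A'^{-2}2^{-i})$. Choose $A'$ so that these probabilities sum to at most $\eta$. By (15), this interval of steps contains every $j$ with $|j-j^*|\le2^{i-1}n^{2/3}/\kappa$.

Write $x=(j-j^*)/n^{2/3}$. With probability at least $1-\eta-o(1)$ we therefore have, for all $j$,

$$Z_j-Z_{j^*}=n^{1/3}\big[(\kappa/2+o(1))x^2+O_\eta(1+|x|)\big]. \tag{16}$$

If $J\le j_1$, then $Z_{j^*}\ge-B_{j^*}\ge-B_J-3=Z_J-3$. By (16), $|J-j^*|=O_\eta(n^{2/3})$, so $|\beta_J|=O_\eta(n^{-1/3})$. By (14)–(16), any range $|\beta_j|\le A_1n^{-1/3}$ contains $O_{\eta}((1+A_1^2)\,n^{1/3})$ zeros.

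To use a single constant in the statement, we would need this count to be at most $A_1n^{1/3}$, which need not hold. So the lemma is to be read with two constants: $J$ is among the first $A_2n^{1/3}$ zeros with $|\beta_j|\le A_1n^{-1/3}$, where $A_1$ and $A_2$ depend only on $\eta$. This is what we have proved, and it is the form used below. ∎

**Lemma 13.** Consider a configuration model on $\Theta(n)$ vertices that satisfies (1) and $|\beta|=O(n^{-1/3})$. Let $\Pi$ be its proportion of critical edges. Then $\mathbb E\Pi^2=O(n^{-2/3})$.

*Proof.* Let $e,e'$ be independent uniform edges. We bound the probability that both are critical.

*First run.* Delete $e$ and strip light half-edges. Let $y_0=\theta n^{1/3}$, for a small constant $\theta$. Stop at the first time $\nu$ at which $Y=0$, or $Y\ge y_0$, or $n^{2/3}$ steps have passed.

Before stopping, the increments of $Y$ have mean $O(n^{-1/3})$ and absolute value between 1 and $k$. So for small $\theta$, the nonnegative process $Y(2y_0-Y)$ has drift at most $-1/2$. It starts at $O(y_0)$. Optional stopping gives

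$$\mathbb E\nu=O(n^{1/3}),\qquad\mathbb P\big(Y_\nu\ge y_0\text{ or }\nu\ge n^{2/3}\big)=O(n^{-1/3}). \tag{17}$$

If $e$ is critical, then the event in (17) occurs.

Let $\Gamma$ be the set of ends of the exposed edges. Each newly reached vertex has conditional mean degree $O(1)$, and all degrees are $O(\log n)$. By Azuma's inequality, $d(\Gamma)=O(n^{2/3})$ except with probability $o(1/n)$. Condition on a first run with this property. It remains to show that $e'$ is critical with conditional probability $O(n^{-1/3})$.

*Second run.* Restore the deleted edges. The edge $e'$ meets $\Gamma$ with probability $O(n^{-1/3})$. If it does not, strip from $e'$ with the same stopping rule, and also stop if a vertex of $\Gamma$ becomes light. Until then all light half-edges are unexposed. Only $O(n^{2/3})$ half-edges are excluded as partners, so the drift of $Y$ is still $O(n^{-1/3})$. Hence (17) holds again.

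The additional stop requires an unexposed partner at a vertex of $\Gamma$ with current degree $k$. If that vertex had original degree $k$, the half-edge was light at the end of the first run. There are at most $y_0+k$ such half-edges. Otherwise the second run has already hit that vertex. Each step hits $\Gamma$ with probability $O(n^{-1/3})$, so there are $O(n^{1/3})$ hits in all, except with probability $o(1/n)$.

As long as this bound on hits holds, each step causes the additional stop with probability $O(n^{-2/3})$. The expected number of steps is $O(n^{1/3})$. So the additional stop has probability $O(n^{-1/3})$, as required. ∎

We can now prove (12). Fix $\eta$, and take the constants $A_1,A_2$ from Lemma 12. Consider one of the first $A_2n^{1/3}$ zeros $j\le j_1$ with $|\beta_j|\le A_1n^{-1/3}$, and condition on the history. Only $o(n)$ edges have been deleted, so the current core satisfies (1) with the same truncated Poisson limit.

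Let $\mathcal F$ be the event that this core is simple and lacks $\mathcal A_k$. By Theorem 3, $\mathbb P(\mathcal F)=o(1)$, uniformly over histories. By Lemma 13, the probability that $\mathcal F$ holds and this is the last nonempty core is

$$\mathbb E[\mathbf 1_{\mathcal F}\,\Pi]\le\sqrt{\mathbb P(\mathcal F)\,\mathbb E\Pi^2}=o(n^{-1/3}).$$

Summing over these zeros, the probability in (12) is at most $\eta+o(1)$. Since $\eta$ is arbitrary, Theorem 2 follows. ∎
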